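\documentclass[a4paper,10pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\BV}{BV}
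\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Euclidean charts for $\BV$ functions and\\ De Giorgi's theorem in non-Riemannian $\CD$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study functions of bounded variation over $\CD(K,N)$ spaces whose cotangent norms are $2$-uniformly convex and $2$-uniformly smooth. The main result is that every $\BV$ map coincides with Euclidean $\BV$ maps in countably many bi-Lipschitz charts, whose density points carry its whole total variation. De Giorgi's rectifiability theorem, constancy of the dimension in codimension one and Alberti's rank-one theorem follow.\\
No infinitesimal Hilbertianity, non-collapsing or non-branching assumption is made. To our knowledge the existence of such charts is new also for $\RCD(K,N)$ spaces and Ricci limits.
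\end{abstract}

\tableofcontents

\section*{Introduction}

The curvature-dimension condition $\CD(K,N)$ of Lott--Villani and Sturm \cite{LV09,S06} is satisfied by Finsler manifolds as well as by Riemannian ones \cite{O09}. Its structure theory, however, has mostly been developed for the Riemannian subclass $\RCD(K,N)$, where the heat flow is linear and Bochner's inequality controls Hessians. Those spaces are rectifiable \cite{MN19}, have constant dimension \cite{BS20} and do not branch \cite{D20}. For general $\CD(K,N)$ spaces rectifiability is a well-known open problem. It has been obtained under assumptions on the density of the measure, together with uniqueness of tangents in \cite{MMR25,MR26} and in the non collapsed case in \cite{L26}.

The gap is wider in codimension one. Ambrosio, Bru\`e and Semola \cite{ABS19} used the equality case of the $1$-Bakry--\'Emery inequality to find half-spaces among the blow-ups of a set of finite perimeter in an $\RCD(K,N)$ space, and asked about the rectifiability of the boundary and the structure of the perimeter measure. Bru\`e, Pasqualetto and Semola answered in \cite{BPS23a,BPS23b}, and the rank-one theorem and the chain rule followed in \cite{ABP22,BG23}. All of these works rest on the splitting theorem and on second order calculus. Neither tool is at our disposal once the Laplacian is nonlinear.

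The aim of this paper is to obtain the fine structure of $\BV$ functions without the Riemannian assumption. We ask only that the parallelogram law hold up to a constant $\Lambda\ge1$, as large as one likes:
\begin{equation}\label{eq:ell}
\Lambda^{-1}|\di g|^2\le\tfrac12|\di f+\di g|^2+\tfrac12|\di f-\di g|^2-|\di f|^2\le\Lambda|\di g|^2\qquad\text{$\meas$-a.e.}
\end{equation}
for all Lipschitz $f,g$. We call such spaces \emph{elliptic}. The case $\Lambda=1$ is the $\RCD$ one. The class contains all limits, collapsed or not, of reversible Finsler manifolds with ${\rm Ric}_N\ge K$ and uniformly elliptic norms (Remark~\ref{rem:examples}). Some assumption on the norms is necessary for our conclusions, because the dimension of a $\CD(K,N)$ space need not be constant \cite{M22}.

Instead of adapting the Euclidean theorems one at a time, we prove a transfer principle, Theorem~\ref{thm:main}. There is an integer $n$, depending only on the space, with the following property. Given $f\in\BV_\loc(X;\R^k)$, one can find compact sets $A_i\subset X$, bi-Lipschitz embeddings $\Phi_i:A_i\to\R^n$ and maps $F_i\in\BV_\loc(\R^n;\R^k)$ such that
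\begin{equation}\label{eq:intro}
f=F_i\circ\Phi_i\quad\text{$\meas$-a.e.\ on $A_i$},\qquad\text{$|Df|$-a.e.\ point is an $\meas$-density point of some $A_i$},
\end{equation}
and $\Phi_i$ identifies the total variations up to bounded factors. In the $\RCD$ case it was known that $|Df|$ can be read in bi-Lipschitz coordinates \cite{BPS23a,ABP22,BG23}. The new feature in \eqref{eq:intro} is that $f$ itself becomes a Euclidean $\BV$ map, on sets which asymptotically fill the space around almost every point of its jump and Cantor parts.

For a set $E$ of locally finite perimeter we deduce in Corollary~\ref{cor:DG} that
\[
|D\chi_E|=\theta\,\haus^{n-1}\res\Sigma
\]
with $\Sigma$ countably $(n-1)$-rectifiable, and that every blow-up of $(X,E)$ at a point of $\Sigma$ is bi-Lipschitz equivalent to $\R^n$ with a half-space. The rank-one theorem is Corollary~\ref{cor:rank}. The proof has three steps.
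\begin{itemize}
\item[1)] We deduce from convexity of the entropy that the Hopf--Lax semigroup propagates upper bounds on the nonlinear Laplacian. For $\RCD$ spaces this is a result of Mondino and Semola \cite{MS21}, proved with the heat flow. We then lower a Kantorovich potential slightly in two disjoint balls and let it evolve. The two perturbations stay almost disjoint, which the weak Harnack inequality forbids if their centres come too close. This gives a form of Mather's shortening lemma (see \cite[Chapter~8]{V09} for the smooth statement). Estimates of this kind for most pairs of nearby geodesics are due to Colding--Naber \cite{CN12} and Deng \cite{D20}.
\item[2)] Composing contractions along geodesics, we build Lipschitz maps into the fibres of a Lipschitz function. When the construction cannot be continued, it yields a bi-Lipschitz chart. As in \cite{CN12,BS20}, flows then spread the dimension over the whole space.
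\item[3)] We slice $f$ along the geodesics issuing from a point. A maximal function estimate shows that the slices depend in a Lipschitz way on the geodesic, on large sets. This idea comes from the rectifiability criterion for metric currents in \cite{AK00b}. A Whitney extension of the slices produces $F_i$.
\end{itemize}

Section~\ref{sec:prel} lists the results that we quote. The three steps occupy Sections~\ref{sec:short}, \ref{sec:charts} and \ref{sec:BV}, and Appendix~\ref{sec:app} contains two lemmas on supersolutions.

Two problems are left open. We do not prove rectifiability of $\CD(K,N)$ spaces without \eqref{eq:ell}, on which our use of the Harnack inequality depends. Moreover, we identify the blow-ups at boundary points only up to bi-Lipschitz maps. In the $\RCD$ case they are known to be Euclidean half-spaces, and we do not know whether in general they are isometric to half-spaces of normed spaces.

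\section{Preliminaries}\label{sec:prel}

We write $a\asymp b$, for numbers or measures, if $C^{-1}b\le a\le Cb$. Geodesics are minimizing, have constant speed and, unless otherwise stated, are defined on $[0,1]$. We put $\dist_p:=\dist(p,\cdot)$ and $c_\tau:=\dist^2/(2\tau)$, and we denote by $\lip f$ the pointwise Lipschitz constant.

\subsection{$\CD(K,N)$ metric measure spaces}

Throughout, $(X,\dist,\meas)$ is a $\CD(K,N)$ space in the sense of \cite{S06}, with $1<N<\infty$, $\supp\meas=X$ and more than one point. We may assume $K\le0$. We use the following facts from \cite{S06,R12}.
\begin{itemize}
\item[(a)] $X$ is proper and geodesic, with Hausdorff dimension at most $N$. On balls of bounded radius $\meas$ is uniformly doubling and a $(1,1)$-Poincar\'e inequality holds.
\item[(b)] Let $\Ent(\rho\meas):=\int\rho\log\rho\di\meas$. For compactly supported probabilities $\mu_0,\mu_1$ of finite entropy there is a probability $\pi$ on geodesics, inducing an optimal plan between them, whose time marginals satisfy
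\[
\Ent(\mu_t)\le(1-t)\Ent(\mu_0)+t\Ent(\mu_1)+\tfrac{|K|}2t(1-t)W_2^2(\mu_0,\mu_1).
\]
\item[(c)] If $A\subset\overline B_R(p)$ is compact, the points $\gamma_t$ of the geodesics from $p$ to $A$ form a set of measure at least $\beta_R(t)\meas(A)$. Here $\beta_R$ is continuous and positive on $(0,1]$, with $\beta_R(1)=1$.
\end{itemize}
For $f$ continuous and bounded below, set $Q_\tau f(y):=\min_X(f+c_\tau(\cdot,y))$. This function is locally Lipschitz in $(\tau,y)\in(0,\infty)\times X$, tends to $f$ locally uniformly as $\tau\downarrow0$, and satisfies (see \cite[Section~3]{AGS14})
\begin{equation}\label{eq:HJ}
\partial_\tau Q_\tau f+\tfrac12(\lip Q_\tau f)^2=0\qquad\text{$\Leb^1\otimes\meas$-a.e.}
\end{equation}

\subsection{Calculus tools and ellipticity}

By (a) and \cite{C99}, almost all of $X$ is covered by countably many Borel sets $U$, each with a Lipschitz map $\mathsf y:X\to\R^k$ with respect to which every Lipschitz function has a unique differential a.e.\ in $U$. We call $(U,\mathsf y)$ a \emph{Cheeger chart}. By \cite{DMR17},
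\begin{equation}\label{eq:DMR}
\mathsf y_\#(\meas\res U)\ll\Leb^k.
\end{equation}
The cotangent spaces carry norms for which $|\di f|=\lip f$ a.e.\ when $f$ is locally Lipschitz, and $|\di f|$ is the minimal weak upper gradient. The space $W^{1,2}(X)$ is reflexive and Lipschitz functions are dense in it.

\begin{definition}
The space is \emph{elliptic} if \eqref{eq:ell} holds for some $\Lambda\ge1$ and all Lipschitz $f,g$.
\end{definition}

We assume ellipticity from now on. In a.e.\ cotangent space, the second derivative of $H:=\frac12|\cdot|^2$ along any line with direction $\xi$ lies between $\Lambda^{-1}|\xi|^2$ and $\Lambda|\xi|^2$. So $H$ is differentiable, and the gradient $\nabla f:=DH(\di f)$ satisfies $\nabla(-f)=-\nabla f$ and
\begin{equation}\label{eq:mono}
(\di f-\di g)(\nabla f-\nabla g)\ge\Lambda^{-1}|\di f-\di g|^2,\qquad|\nabla f-\nabla g|\le\Lambda|\di f-\di g|.
\end{equation}

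\begin{remark}\label{rem:examples}
A complete reversible Finsler manifold with ${\rm Ric}_N\ge K$ and $\Lambda^{-1}F^2(w)\le g_v(w,w)\le\Lambda F^2(w)$ is an elliptic $\CD(K,N)$ space \cite{O09}. So is any pointed measured Gromov--Hausdorff limit of such manifolds. Indeed, the integrated form of \eqref{eq:ell} passes to the limit by Mosco convergence of the Cheeger energies \cite{GMS15}. To recover the pointwise form, apply it to $\eta\,s_j(g)$ in place of $g$, where $s_j\to0$ are sawtooth functions with slopes $\pm1$, and then let the cut-off $\eta$ tend to a characteristic function.
\end{remark}

For a vector field $b\in L^2_\loc$ and a constant $M$, we write $\dive b\le M$ in an open set $U$ if
\begin{equation}\label{eq:div}
-\int\di\zeta(b)\di\meas\le M\int\zeta\di\meas
\end{equation}
for all nonnegative $\zeta\in W^{1,2}$ with compact support in $U$. We put $\Delta f:=\dive\nabla f$. Gigli's Laplacian comparison theorem for infinitesimally strictly convex $\CD(K,N)$ spaces \cite[Chapter~5]{G15} gives
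\begin{equation}\label{eq:comp}
\Delta(\dist_p^2/2)\le C(K,N,R)\qquad\text{in }B_R(p).
\end{equation}
If $\Delta f\le M$ and $\Delta g\le M$, then $\Delta\min\{f,g\}\le M$. To see this, test with $\zeta\vartheta$ and $\zeta(1-\vartheta)$, where $\vartheta=\min\{1,(g-f)_+/\eps\}$, and discard the term containing $\di\vartheta$ by \eqref{eq:mono}.

For $M\ge0$, call $v\in W^{1,2}_\loc(U)$ an \emph{$M$-supersolution} if some vector field $b$ satisfies
\[
|b|\le\Lambda|\di v|,\qquad\di v(b)\ge\Lambda^{-1}|\di v|^2,\qquad\dive b\le M.
\]
By \eqref{eq:mono}, if $\Delta f\le M_1$ and $\Delta g\ge-M_2$, then $f-g$ is an $(M_1+M_2)$-supersolution. If \eqref{eq:div} is known only for test functions bounded by a multiple of $(k-v)_+$, then $\min\{v,k\}$ is still an $M$-supersolution: test with $\zeta\min\{1,(k-v)_+/\eps\}$.

\begin{lemma}[Weak Harnack inequality]\label{lem:harnack}
There are $\sigma>0$, $L\ge2$ and $C$, depending only on $K,N,\Lambda$, such that every bounded nonnegative $M$-supersolution in $B_{Lr}(x)$, $r\le1$, satisfies
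\[
\Big(\fint_{B_r(x)}v^\sigma\di\meas\Big)^{1/\sigma}\le C\Big(\operatorname*{ess\,inf}_{B_r(x)}v+Mr^2\Big).
\]
\end{lemma}

This is Moser's estimate. With $w=v+Mr^2+\eps$ and $\beta>0$, the test function $\eta^2w^{-\beta}$ gives
\[
\int\eta^2w^{-\beta-1}|\di w|^2\di\meas\le C(1+\beta^{-2})\int\big(|\di\eta|^2+r^{-2}\eta^2\big)w^{1-\beta}\di\meas,
\]
and the iteration needs only these inequalities and (a); see \cite[Chapter~8]{BB11}.

\subsection{Functions of bounded variation}

We use the relaxation definition of $\BV$ from \cite{Mi03}. For vector-valued $f$ we put $|Df|:=\sum_i|Df_i|$. Let $\osc(f,B):=\fint_B\fint_B|f(y)-f(z)|\di\meas\di\meas$ and $f_B:=\fint_Bf\di\meas$. Fact (a) implies that, for some $q>1$, all $r\le1$ and all open $U$,
\begin{gather}
\Big(\fint_{B_r(x)}|f-f_{B_r(x)}|^q\di\meas\Big)^{1/q}\le Cr\frac{|Df|(B_{2r}(x))}{\meas(B_r(x))},\label{eq:SP}\\
|Df|(U)\le C\liminf_{r\downarrow0}\frac1r\int_U\osc(f,B_r(x))\di\meas(x).\label{eq:KS}
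\end{gather}
The first is the Sobolev--Poincar\'e inequality and the second follows by discrete convolution; see \cite{BB11,Mi03,MMS16}. We also need the following result of Ambrosio and Di Marino \cite{ADM14}.

\begin{theorem}\label{thm:ADM}
Let $f\in\BV_\loc(X)$ and let $\pi$ be a finite measure on $\ell$-Lipschitz curves in a bounded set, with time marginals at most $C\meas$. For $\pi$-a.e.\ $\gamma$ one has $f\circ\gamma\in\BV(0,1)$ and $|f(\gamma_1)-f(\gamma_0)|\le|D(f\circ\gamma)|(0,1)$. Moreover
\[
\int\gamma_\#|D(f\circ\gamma)|\di\pi(\gamma)\le C\ell\,|Df|.
\]
\end{theorem}

\section{Propagation of Laplacian bounds and shortening theorem}\label{sec:short}

In this section we compare the distance between two almost optimal trajectories at different times. Fix $o\in X$, $R\ge1$ and $\kappa\in(0,1/2)$. Take finitely many points $p_i,q_j\in B_R(o)$ and numbers $a_i,b_j\in[-R,R]$ with $b_j-a_i\le c_1(p_i,q_j)$, and set
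\begin{equation}\label{eq:pot}
\psi_t:=\min_i\big(a_i+c_t(p_i,\cdot)\big),\qquad\bar\psi_t:=\max_j\big(b_j-c_{1-t}(\cdot,q_j)\big).
\end{equation}
Then $\bar\psi_t\le\psi_t$ and $Q_{t-s}\psi_s=\psi_t$, and both families solve the Hamilton--Jacobi equation in \eqref{eq:HJ}. For $s<t$, the \emph{defect} of a pair $(x,y)$ is
\[
\psi_s(x)+c_{t-s}(x,y)-\bar\psi_t(y).
\]
It bounds both $(\psi_s-\bar\psi_s)(x)$ and $(\psi_t-\bar\psi_t)(y)$ from above.

\begin{theorem}\label{thm:short}
There is $C=C(K,N,\Lambda,R,\kappa)$ with the following property. If $\kappa\le s<t\le1-\kappa$ and the pairs $(x,y)$, $(x',y')$ have defect at most $\delta\in[0,1]$, then
\begin{equation}\label{eq:short}
\dist(x,x')\le C\big(\dist(y,y')+\sqrt\delta\big),\qquad\dist(y,y')\le C\big(\dist(x,x')+\sqrt\delta\big),
\end{equation}
and
\begin{equation}\label{eq:vol}
C^{-1}\meas(B_r(x))\le\meas(B_r(y))\le C\meas(B_r(x))\qquad\text{for }\sqrt\delta\le r\le1.
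\end{equation}
\end{theorem}

The role of the curvature bound is isolated in the next proposition.

\begin{proposition}\label{prop:HL}
Let $f\in W^{1,2}_\loc(X)$ be continuous and bounded below, let $\tau>0$ and let $U,V$ be open. Assume that $\Delta f\le M$ in $U$ and that, for $y\in V$, every minimizer $x$ of $f+c_\tau(\cdot,y)$ lies in $U$ and satisfies $\dist(x,y)\le D$. Then
\[
\Delta Q_\tau f\le M+|K|D^2/\tau\qquad\text{in }V.
\]
\end{proposition}

Its proof requires two differentiation lemmas, which are variants of arguments in \cite{G15}.

\begin{lemma}\label{lem:first}
Let $\varphi,g$ be locally Lipschitz and $\tau>0$. For $\meas$-a.e.\ $x$, every geodesic $\gamma$ with $\gamma_0=x$ such that $x$ minimizes $\varphi+c_\tau(\cdot,\gamma_1)$ satisfies
\[
(g\circ\gamma)'(0)=\tau\di g(\nabla\varphi)(x).
\]
\end{lemma}

\begin{proof}
Let $\ell$ be the length of $\gamma$. By minimality the descending slope of $\varphi$ at $x$ is at most $\ell/\tau$, and $\varphi(\gamma_t)-\varphi(x)\ge(t-t^2/2)\ell^2/\tau$. The descending slope is an upper gradient, so it equals $\lip\varphi=|\di\varphi|$ a.e. Hence $|\di\varphi|(x)=\ell/\tau$, and we may assume $\ell>0$. At a.e.\ $x$ we have $\lip(\varphi+\eps g)=|\di\varphi+\eps\di g|$ for all $\eps\in\R$, so
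\[
\eps\big(g(\gamma_t)-g(x)\big)\le t\ell\big(|\di\varphi+\eps\di g|-|\di\varphi|\big)(x)+o(t).
\]
Divide by $t$, let $t\downarrow0$, and then let $\eps\to0$ from both sides.
\end{proof}

\begin{lemma}\label{lem:tangent}
Let $\mu=\eta^4\meas$ and $\nu$ be compactly supported probabilities, with $\eta\ge0$ Lipschitz. Let $\varphi$ be locally Lipschitz, and suppose that every optimal plan from $\mu$ to $\nu$ is concentrated on pairs $(x,y)$ such that $x$ minimizes $\varphi+c_\tau(\cdot,y)$. Then
\[
\tau\int\di(\eta^4)(\nabla\varphi)\di\meas\le\Ent(\nu)-\Ent(\mu)+\tfrac{|K|}2W_2^2(\mu,\nu).
\]
\end{lemma}

\begin{proof}
Assume $\Ent(\nu)<\infty$ and take $\pi$ from (b). The measures $\mu_t$ live in a fixed ball, so Jensen's inequality gives $\Ent(\mu_t)\ge\int\log(\eta^4+t^2)\di\mu_t-Ct^2$. Thus
\[
\frac{\Ent(\mu_t)-\Ent(\mu)}t\ge\int\frac{\log(\eta^4(\gamma_t)+t^2)-\log(\eta^4(\gamma_0)+t^2)}t\di\pi-Ct.
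\]
The derivative of $u\mapsto\log(u^4+t^2)$ is at most $C/(u+\sqrt t)$, and $|\eta(\gamma_t)-\eta(\gamma_0)|\le Ct$. For small $t$ the integrand is therefore dominated by $C/\eta(\gamma_0)\in L^1(\pi)$. By Lemma~\ref{lem:first} it converges to $4\tau\eta^{-1}\di\eta(\nabla\varphi)$ evaluated at $\gamma_0$. The conclusion follows from (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:HL}]
Fix a probability $\mu=\eta^4\meas$, with $\eta\ge0$ Lipschitz and $S:=\supp\eta$ compact in $V$. Let $\mathcal K$ be the compact set of pairs $(x,y)\in X\times S$ with $f(x)+c_\tau(x,y)=Q_\tau f(y)$. Let $B$ be a closed ball whose interior contains both projections of $\mathcal K$.

\smallskip\noindent\textbf{Step 1.} We find a plan concentrated on $\mathcal K$, with marginals $\nu$ and $\mu$, such that
\begin{equation}\label{eq:entropy}
\Ent(\nu)\le\Ent(\mu)+\tau M+|K|D^2/2.
\end{equation}
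For $\eps>0$ choose a Lipschitz $f_\eps$ with $|f_\eps-f|\le\eps$ on $B$ and $\int_B|\di f_\eps-\di f|^2\di\meas\le\eps^5$. It is obtained by truncating a Lipschitz approximation in $W^{1,2}$ between two Lipschitz functions lying slightly below and slightly above $f$. For $\zeta:S\to\R$ put $\zeta^c:=\max_{y\in S}(\zeta(y)-c_\tau(\cdot,y))$, and consider
\[
\int\zeta\di\mu+\int_B(f_\eps-\zeta^c)\rho\di\meas+\frac{4\eps}5\int_B\rho^{5/4}\di\meas.
\]
Here $\rho$ ranges over the probability densities in $L^{5/4}(B)$, and $\zeta$ over the compact convex set of $(\diam B/\tau)$-Lipschitz functions vanishing at a fixed point. The functional is convex, weakly lower semicontinuous and coercive in $\rho$, and concave and continuous in $\zeta$. By the minimax theorem it has a saddle point $(\rho,\zeta)$.

Maximality of $\zeta$ and Kantorovich duality show that every optimal plan from $\rho\meas$ to $\mu$ is concentrated on
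\begin{equation}\label{eq:contact}
\{(x,y):\varphi(x)=\zeta(y)-c_\tau(x,y)\},\qquad\varphi:=\zeta^c.
\end{equation}
Minimality of $\rho$ shows, after adding a constant to $\zeta$, that
\[
\rho=\omega^4,\qquad\omega:=\eps^{-1}(\varphi-f_\eps)_+\quad\text{on }B.
\]
The functions $\varphi-f$ are equicontinuous on $B$ and $\int_B(\varphi-f_\eps)_+^4\di\meas=\eps^4$. Hence $\varphi\le f+o(1)$ uniformly on $B$ as $\eps\downarrow0$, and so $\zeta\le Q_\tau f+o(1)$ on $S$. A pair in \eqref{eq:contact} with $x\in\supp\rho$ therefore satisfies $f(x)+c_\tau(x,y)\le Q_\tau f(y)+o(1)$, and is within $o(1)$ of $\mathcal K$. In particular, for small $\eps$ the extension of $\omega$ by zero is Lipschitz, has compact support in $U$, and is at most $1/\eps$.

On $\{\omega>0\}$ we have $\di\varphi=\di f_\eps+\eps\di\omega$. Using \eqref{eq:mono} twice and $\Delta f\le M$, we get
\begin{align*}
\int\di\rho(\nabla\varphi)\di\meas
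&\ge\int\di\rho(\nabla f)\di\meas+4\int\omega^3\Big(\frac\eps\Lambda|\di\omega|^2-\Lambda|\di\omega||\di f_\eps-\di f|\Big)\di\meas\\
&\ge-M-\Lambda^3\eps^{-4}\int_B|\di f_\eps-\di f|^2\di\meas\ge-M-\Lambda^3\eps.
\end{align*}
Lemma~\ref{lem:tangent} gives \eqref{eq:entropy} for $\rho\meas$, up to an error $o(1)$. By lower semicontinuity of the entropy, a weak limit of the optimal plans has the required properties.

\smallskip\noindent\textbf{Step 2.} We have $c_\tau(x,y)\ge Q_\tau f(y)-f(x)$ on $X\times S$, with equality exactly on $\mathcal K$. By Step 1, every optimal plan between $\nu$ and $\mu$ is thus concentrated on $\mathcal K$. Lemma~\ref{lem:tangent} with $\varphi=-Q_\tau f$, together with \eqref{eq:entropy}, gives
\[
-\tau\int\di(\eta^4)(\nabla Q_\tau f)\di\meas\le\tau M+|K|D^2.
\]
A nonnegative Lipschitz test function $\xi$ is the $W^{1,2}$ limit of $((\xi+\eps)^{1/4}-\eps^{1/4})^4$, so the proof is complete.
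\end{proof}

The next two lemmas do not involve curvature and are proved in Appendix~\ref{sec:app}. The first one lowers a function in a small ball while keeping an upper bound on its Laplacian.

\begin{lemma}\label{lem:dip}
There is $c_0=c_0(K,N,\Lambda)\in(0,1)$ with the following property. Let $\psi:X\to\R$ be locally Lipschitz, with $\Delta\psi\le M$ in an open set $U\supset\overline B_{2r}(x)$, where $M>0$ and $r\le1$. Then there is a continuous $f\in W^{1,2}_\loc(X)$, equal to $\psi$ outside $B_r(x)$, such that
\[
\Delta f\le2M\text{ in }U,\qquad\psi-Mr^2\le f\le\psi,\qquad f(x)\le\psi(x)-c_0Mr^2.
\]
\end{lemma}

The second one says that subsolutions which are large at nearby points must overlap.

\begin{lemma}\label{lem:overlap}
For $c\in(0,1)$ there is $\theta=\theta(c,K,N,\Lambda)\in(0,1)$ with the following property. Let $M>0$, $r\le1$, and let $-w_1,-w_2$ be continuous $M$-supersolutions in $B_r(y)$, possibly equal, with $w_i\le Mr^2$ and $\sup_{B_{\theta r}(y)}w_i\ge cMr^2$. Then
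\[
\int_{B_r(y)}\big(\min\{w_1,w_2\}\big)_+\di\meas\ge\theta Mr^2\meas(B_r(y)).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
All times belong to $[\kappa,1-\kappa]$, and all constants depend only on $K,N,\Lambda,R,\kappa$. The sets $\{\psi_u-\bar\psi_u\le1\}$ lie in a ball $B_{R_1}(o)$. Put $V:=B_{R_1+3}(o)$. For $z\in V$ and $z'\in X$ we have $\psi_s(z)-\psi_s(z')\le C\dist(z,z')$. So, if $\psi_s-1\le f\le\psi_s$ and $\tau\le1$, every minimizer $z'$ of $f+c_\tau(\cdot,z)$ satisfies $\dist^2(z,z')\le C\tau$. These minimizers lie in a fixed ball $U\supset V$. By \eqref{eq:comp} there is $M\ge1$ such that $\Delta\psi_u\le M$ and $\Delta\bar\psi_u\ge-M$ in $U$.

\smallskip\noindent\textbf{Step 1.} Let $r>0$ satisfy $2\delta/c_0\le Mr^2\le1$. Take $f$ from Lemma~\ref{lem:dip}, applied to $\psi_s$ and $B_r(x)$, and put
\[
f_u:=Q_{u-s}f,\qquad W_u:=(\bar\psi_u-f_u)_+\qquad(s\le u\le t).
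\]
Since $f_u\ge\psi_u-Mr^2$, we have $W_u\le Mr^2$ and $\supp W_u\subset B_{R_1}(o)$. Moreover $W_s=0$ outside $B_r(x)$, and
\begin{equation}\label{eq:height}
W_t(y)\ge\bar\psi_t(y)-f(x)-c_{t-s}(x,y)\ge c_0Mr^2-\delta\ge c_0Mr^2/2.
\end{equation}
By Proposition~\ref{prop:HL}, $\Delta f_u\le C$ in $V$.

On $\{W_u>0\}$ we have $\partial_uW_u=H(\di f_u)-H(\di\bar\psi_u)$ a.e. Convexity of $H$ then yields
\[
-\di W_u(\nabla\bar\psi_u)\le\partial_uW_u\le-\di W_u(\nabla f_u)\qquad\text{a.e.\ in }(s,t)\times X.
\]
Integrating the second inequality, we obtain
\begin{equation}\label{eq:upper}
\int W_t\di\meas\le e^{C(t-s)}\int W_s\di\meas\le Cr^2\meas(B_r(x)).
\end{equation}
The function $f_t-\bar\psi_t$ is a $C$-supersolution in $V$. By \eqref{eq:height} and Lemma~\ref{lem:overlap} with $w_1=w_2$, the left hand side of \eqref{eq:upper} is at least $C^{-1}r^2\meas(B_r(y))$. Hence $\meas(B_r(y))\le C\meas(B_r(x))$. Doubling extends this to the whole range in \eqref{eq:vol}. The reverse inequality follows by time reversal, which replaces $(\psi_u,\bar\psi_u)$ with $(-\bar\psi_{1-u},-\psi_{1-u})$.

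\smallskip\noindent\textbf{Step 2.} Construct $W'_u$ in the same way from $(x',y')$, with the same $r$. Let $\theta$ be the constant of Lemma~\ref{lem:overlap} used above, and suppose that
\begin{equation}\label{eq:absurd}
\dist(x,x')\ge2r,\qquad\dist(y,y')<\theta r.
\end{equation}
The function $Z_u:=\max\{W_u,W_u'\}$ also satisfies $\partial_uZ_u\ge-\di Z_u(\nabla\bar\psi_u)$ a.e., and $Z_s=W_s+W_s'$. Since $\Delta\bar\psi_u\ge-M$,
\[
\int Z_t\di\meas\ge e^{-M(t-s)}\int(W_s+W_s')\di\meas.
\]
Subtract this from the sum of the first inequalities in \eqref{eq:upper} for $W$ and $W'$. With \eqref{eq:vol} and doubling we find
\[
\int\min\{W_t,W_t'\}\di\meas\le C(t-s)r^2\big(\meas(B_r(x))+\meas(B_r(x'))\big)\le C(t-s)r^2\meas(B_r(y)).
\]
By Lemma~\ref{lem:overlap} the same integral is at least $C^{-1}r^2\meas(B_r(y))$. So \eqref{eq:absurd} is impossible when $t-s\le\tau_0$, for a suitable constant $\tau_0>0$.

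Choosing $r$ slightly larger than $C(\dist(y,y')+\sqrt\delta)$ proves the first inequality in \eqref{eq:short} for $t-s\le\tau_0$. If this $r$ is too large to be admissible, the inequality is trivial because $x,x'\in V$. In general, divide the geodesics from $x$ to $y$ and from $x'$ to $y'$ into $\lceil1/\tau_0\rceil$ equal parts. Each part has defect at most $\delta$ on its own time interval, so the estimate can be iterated. Time reversal gives the second inequality.
\end{proof}

Let us record what the theorem says about geodesics issuing from a point $p$. For $R\ge2$, let $X^p_R$ be the compact set of points $\gamma_{1-1/R}$, where $\gamma$ starts at $p$ and has length at most $R$. Put $X^p:=\bigcup_RX^p_R$.

\begin{corollary}\label{cor:rays}
Two unit speed geodesics from $p$ which meet at a point interior to both coincide as long as both are defined. Each $y\in X^p$ is joined to $p$ by a unique geodesic $t\mapsto\Gamma^p_t(y)$, with $\Gamma_0^p(y)=p$. Furthermore:
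\begin{itemize}
\item[(i)] $\meas(X\setminus X^p)=0$ and $(\Gamma^p_t)_\#(\meas\res B_R(p))\le\beta_R(t)^{-1}\meas$;
\item[(ii)] $\Gamma^p_t$ maps $X^p_R$ into itself and, uniformly for $y,y'\in X^p_R$, $t\in[1/R,1]$ and $r\le1$,
\[
\dist(\Gamma^p_t(y),\Gamma^p_t(y'))\asymp\dist(y,y'),\qquad\meas(B_r(\Gamma^p_t(y)))\asymp\meas(B_r(y));
\]
\item[(iii)] given $x\in X^p$, $u\in(0,1)$ and $\eps>0$, there is $D$ such that for all small $r$
\[
\meas\big(\{y\in B_r(x):\dist(\Gamma^p_u(y),\Gamma^p_u(x))\ge Dr\}\big)\le\eps\,\meas(B_r(x)).
\]
\end{itemize}
\end{corollary}

\begin{proof}
Given one or two geodesics from $p$, use in \eqref{eq:pot} the point $p$ with $a_1=0$ and their endpoints $q_j$ with $b_j=c_1(p,q_j)$. Their subarcs have zero defect. Theorem~\ref{thm:short} gives the first assertion and (ii). Two geodesics from $p$ to $y\in X^p$ have a common prolongation, so they agree. Both statements in (i) now follow from (c).

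For (iii), write $x=\gamma_t$ with $0<t<1$ and use the potentials associated with $\gamma$. The function $e:=\psi_t-\bar\psi_t$ is a nonnegative $C$-supersolution near $x$, and $e(x)=0$. By Lemma~\ref{lem:harnack}, $e\le\lambda r^2$ outside a fraction $C\lambda^{-\sigma}$ of $B_r(x)$; this is the analogue of the mean excess estimate of \cite{CN12}. For the times $ut<t$, the pair $(\Gamma_u^p(y),y)$ has defect $e(y)$. Apply \eqref{eq:short}.
\end{proof}

\section{Existence of charts and constancy of the dimension}\label{sec:charts}

We now describe the space up to $\meas$-negligible sets.

\begin{definition}\label{def:chart}
An \emph{$n$-chart} is a pair $(A,\Phi)$, where $A\subset X$ is compact, $\Phi:A\to\R^n$ is a bi-Lipschitz embedding and $\Phi_\#(\meas\res A)\asymp\Leb^n\res\Phi(A)$. Its \emph{core} $A^\circ$ is the set of $x\in A$ such that $A$ has $\meas$-density one at $x$ and $\Phi(A)$ has Lebesgue density one at $\Phi(x)$.
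\end{definition}

\begin{theorem}\label{thm:rect}
There is an integer $1\le n\le N$ such that countably many $n$-charts cover $\meas$-almost all of $X$. In particular, for $\meas$-a.e.\ $x$ one has $\meas(B_r(x))\asymp r^n$ for $r\le1$, with a constant depending on $x$.
\end{theorem}

We first observe that the gradients of the distance functions detect all derivatives.

\begin{lemma}\label{lem:span}
Let $F=(F_i):X\to\ell^\infty$ be Lipschitz and let $G$ be a bounded Borel function. If $|\di F_i(\nabla\dist_p)|\le G$ a.e.\ for every $i$ and $p$, then $\lip F\le CG$ a.e.
\end{lemma}

\begin{proof}
Let $B=B_r(x)$, $r\le1$, and $p\in B$. By Lemma~\ref{lem:first} with $\varphi=-\dist_p^2/2$ and Corollary~\ref{cor:rays}(i), for a.e.\ $y\in B$ we have
\[
\|F(y)-F(\Gamma^p_{1/2}(y))\|\le2r\int_{1/2}^1G(\Gamma_t^p(y))\di t.
\]
Integrate in $y$ and $p$. Since $\Gamma^p_{1/2}(y)=\Gamma^y_{1/2}(p)$ for a.e.\ pair, we get $\osc(F,B)\le Cr\fint_{B_{2r}(x)}G\di\meas$. Summing over dyadic radii gives
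\[
\|F(y)-F(z)\|\le C\dist(y,z)\big(G_\varrho(y)+G_\varrho(z)\big)\qquad\text{if }\dist(y,z)\le\varrho/C,
\]
where $G_\varrho$ is the maximal function over radii below $\varrho$. Given $\eps>0$, a.e.\ $x$ is a density point of a set on which $G_\varrho\le G(x)+\eps$ for some $\varrho$. As $F$ is Lipschitz and $\meas$ is doubling, $\lip F(x)$ can be computed along that set.
\end{proof}

\begin{definition}
A \emph{$j$-family}, $j\ge0$, consists of a compact set $P\subset X\times\R^j$ of positive $\meas\otimes\Leb^j$ measure and Lipschitz maps $T:P\to X$, $S:P\to\R^j$ such that:
\begin{itemize}
\item[1)] $T_\#((\meas\otimes\Leb^j)\res P)\ll\meas$;
\item[2)] $(T,S):P\to X\times\R^j$ is a bi-Lipschitz embedding;
\item[3)] each $T(x,\cdot)$ is a bi-Lipschitz embedding of its domain.
\end{itemize}
It is \emph{normalized} if $\Theta(T(x,t))=t$ on $P$ for some Lipschitz map $\Theta:X\to\R^j$.
\end{definition}

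\begin{lemma}\label{lem:normal}
If there is a $j$-family, then there is a normalized one.
\end{lemma}

\begin{proof}
Let $g_i$ be the distances from a dense sequence of points, and extend each $g_i\circ T$ to a Lipschitz function on $X\times\R^j$. The metric differential of $T(x,\cdot)$ in direction $\xi$ equals $\sup_i|\xi\cdot\nabla_t(g_i\circ T)|$ a.e.\ \cite[Section~3]{AK00a}. By 3), these gradients span $\R^j$ a.e.\ on $P$. We can therefore choose $\Theta=(g_{i_1},\dots,g_{i_j})$ so that the extension $F$ of $\Theta\circ T$ has invertible $t$-derivative on a subset of $P$ of positive measure.

There are then $c,\varrho>0$ and a compact $P'\subset P$, of positive measure and diameter less than $\varrho$, such that $|F(x,t')-F(x,t)|\ge c|t'-t|$ whenever $(x,t)\in P'$ and $|t'-t|<\varrho$. The map $(x,t)\mapsto(x,F(x,t))$ is bi-Lipschitz on $P'$. By Fubini's theorem, it and its inverse preserve null sets. Compose $T$ and $S$ with the inverse.
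\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
The identity of a closed ball is a $0$-family, while 3) and (a) force $j\le N$. Take a normalized $j$-family with $j$ maximal.

\smallskip\noindent\textbf{Step 1.} Let $g$ be Lipschitz and $p\in X$. Write $z=T(x,t)$ and $\lambda=\nabla_t(g\circ T)(x,t)$. We claim that
\begin{equation}\label{eq:claim}
(\di g-\lambda\cdot\di\Theta)(\nabla\dist_p)(z)=0\qquad\text{for a.e.\ }(x,t)\in P.
\end{equation}
Otherwise there are $c>0$ and $R$ such that, on a set of positive measure, $z\in X^p_R$ and the left hand side has modulus at least $3c/\dist_p(z)$. Let $\eps>0$ be small. Restrict to a subset where $\lambda$ is within $\eps/2$ of a constant $\lambda_0$, and put $h:=g-\lambda_0\cdot\Theta$. Notice that $\Lip h$ is bounded independently of $\eps$. By Lemma~\ref{lem:first} and Egorov's theorem, there are $u_0\in(1/2,1)$ and a compact set $P'$ of positive measure such that
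\[
|h(z)-h(z')|\le\eps|t-t'|,\qquad|h(\Gamma_u^p(z))-h(z)|\ge c(1-u)
\]
whenever $(x,t),(x,t')\in P'$, $z'=T(x,t')$ and $u\in[u_0,1]$. Consequently
\begin{align*}
C\dist(\Gamma_u^p(z),z')&\ge c(1-u)-\eps|t-t'|,\\
C\dist(\Gamma_u^p(z),z')&\ge|t-t'|-C(1-u),
\end{align*}
where the second line uses $\Theta$ and $C$ does not depend on $\eps$. For small $\eps$ we deduce that $\dist(\Gamma_u^p(z),z')\asymp|t-t'|+1-u$.

On $P'\times[u_0,1]$ define
\[
\tilde T(x,t,u):=\Gamma_u^p(T(x,t)),\qquad\tilde S(x,t,u):=(S(x,t),u).
\]
By Corollary~\ref{cor:rays}, these maps are Lipschitz and satisfy 1) and 2). They also satisfy 3), because $\dist(\Gamma_u^p(z),\Gamma_{u'}^p(z'))\asymp\dist(\Gamma^p_{u/u'}(z),z')$ for $u\le u'$. This contradicts the maximality of $j$.

\smallskip\noindent\textbf{Step 2.} Apply Lemma~\ref{lem:span} to $h=g-\xi\cdot\Theta$ for each $\xi\in\mathbb Q^j$, taking for $G$ the essential supremum over $p$ of the functions $|\di h(\nabla\dist_p)|$. We obtain a sequence $(p_l)$ such that, at a.e.\ point,
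\[
\lip(g-\xi\cdot\Theta)\le C\sup_l|(\di g-\xi\cdot\di\Theta)(\nabla\dist_{p_l})|
\]
for all rational $\xi$, and hence for all $\xi\in\R^j$. By \eqref{eq:claim} and 1), $\lip(g-\lambda\cdot\Theta)(z)=0$ for a.e.\ $(x,t)$. Since $\Theta\circ T(\cdot,t)$ is constant, it follows that
\[
g(T(x',t))-g(T(x,t))=o(\dist(x,x'))\qquad\text{as $x'\to x$ in }P_t:=\{x':(x',t)\in P\}.
\]
Fix $t$ such that $\meas(P_t)>0$ and this holds at a.e.\ $x\in P_t$ for all the functions $g_i$ of Lemma~\ref{lem:normal}. Embed $X$ isometrically in $\ell^\infty$ by means of the $g_i$, and extend $T(\cdot,t)$ to a Lipschitz map $F:X\to\ell^\infty$. Then $\di F_i=0$ a.e.\ on $P_t$, and Lemma~\ref{lem:span} gives $\lip F=0$ a.e.\ on $P_t$. So $T(\cdot,t)$ has arbitrarily small Lipschitz constant on compact sets of positive measure. By 2), $S(\cdot,t)$ is a bi-Lipschitz embedding of such a set into $\R^j$.

\smallskip\noindent\textbf{Step 3.} Let $n$ be the least integer such that a set of positive measure embeds bi-Lipschitzly in $\R^n$. Then $1\le n\le N$, as $\meas$ has no atoms. Among the countable unions of compact sets embeddable in $\R^n$, choose one, $Y$, containing each of the others up to a null set. By Corollary~\ref{cor:rays}(ii), the image and the preimage of $Y$ under $\Gamma_{1/2}^p|_{X^p_R}$ are such unions. Using also (i), for every $p$ we get
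\[
\chi_Y(y)=\chi_Y(\Gamma_{1/2}^p(y))\qquad\text{for a.e.\ }y.
\]
Symmetry of the midpoint gives $\chi_Y(y)=\chi_Y(p)$ for a.e.\ pair. Hence $Y$ has full measure.

Finally, let $(U,\mathsf y)$ be a Cheeger chart of dimension $k$ and positive measure. Let $\iota:X\to\R^n$ be Lipschitz, and bi-Lipschitz on one of the compact pieces of $Y$. For a.e.\ $x\in U$ in that piece, differentiability of $\iota$ gives
\[
\dist(x,x')\le C_x|\mathsf y(x')-\mathsf y(x)|+o(\dist(x,x'))
\]
as $x'\to x$ in the piece. So $\mathsf y$ is bi-Lipschitz on each of countably many compact sets covering almost all of $U$. Minimality gives $n\le k$, and \eqref{eq:DMR} gives $k\le n$. Subdividing according to the density in \eqref{eq:DMR}, we obtain $n$-charts. The last assertion holds at every point of their cores.
\end{proof}

\section{$\BV$ functions and sets of finite perimeter in elliptic $\CD(K,N)$ spaces}\label{sec:BV}

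The charts of Theorem~\ref{thm:rect} may miss the singular part of $|Df|$ entirely. In this section we choose charts made of long geodesic segments, and show that they do not. Here are the main results of the paper.

\begin{theorem}\label{thm:main}
Let $(X,\dist,\meas)$ be an elliptic $\CD(K,N)$ space, let $n$ be as in Theorem~\ref{thm:rect} and let $f\in\BV_\loc(X;\R^k)$. There are countably many $n$-charts $(A_i,\Phi_i)$ and maps $F_i\in\BV_\loc(\R^n;\R^k)$ such that:
\begin{itemize}
\item[(i)] $f=F_i\circ\Phi_i$ $\meas$-a.e.\ on $A_i$;
\item[(ii)] $|Df|$ is concentrated on $\bigcup_iA_i^\circ$;
\item[(iii)] for every Lipschitz $h:\R^k\to\R$, with constants independent of $h$,
\[
(\Phi_i)_\#\big(|D(h\circ f)|\res A_i^\circ\big)\asymp|D(h\circ F_i)|\res\Phi_i(A_i^\circ).
\]
\end{itemize}
\end{theorem}

As in \cite{ABS19}, a tangent to $(X,\dist,\meas,E)$ at $x$ is a pointed measured Gromov--Hausdorff limit $(Y,\varrho,\mu,y)$ of rescalings at $x$, together with an $L^1_\loc$ limit $E_\infty$ of $E$.

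\begin{corollary}[De Giorgi's theorem]\label{cor:DG}
Let $E\subset X$ have locally finite perimeter. There are a Borel set $\Sigma$, which is a countable union of bi-Lipschitz images of subsets of $\R^{n-1}$, and a Borel function $\theta:\Sigma\to(0,\infty)$ such that
\[
|D\chi_E|=\theta\,\haus^{n-1}\res\Sigma.
\]
At each $x\in\Sigma$ tangents exist. For every tangent there is a bi-Lipschitz bijection $Y\to\R^n$ taking $\mu$ to a measure comparable with $\Leb^n$ and $E_\infty$ to a half-space, up to a null set.
\end{corollary}

\begin{corollary}[Rank-one theorem]\label{cor:rank}
Let $f\in\BV_\loc(X;\R^k)$, and denote by $|D^s\cdot|$ the part of the total variation which is singular with respect to $\meas$. There is a Borel map $v:X\to\R^k$ such that
\[
|D^s(\xi\cdot f)|=|\xi\cdot v|\,|D^sf|\qquad\text{for all }\xi\in\R^k.
\]
\end{corollary}

The corollaries are proved at the end of the section. We begin by showing that (iii) is a consequence of (i).

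\begin{lemma}\label{lem:compare}
Let $(A,\Phi)$ be an $n$-chart, $g\in\BV_\loc(X)$ and $G\in\BV_\loc(\R^n)$, with $g=G\circ\Phi$ a.e.\ on $A$. Then $\Phi_\#(|Dg|\res A^\circ)\asymp|DG|\res\Phi(A^\circ)$, with constants independent of $g$ and $G$.
\end{lemma}

\begin{proof}
The roles of $X$ and $\R^n$ are symmetric, so it suffices to prove $|Dg|(J)\le C|DG|(\Phi(J))$ for compact $J\subset A^\circ$. By Egorov's theorem we may assume that $\meas(B_{4r}(x)\setminus A)\le\eps(r)\meas(B_{4r}(x))$ for $x\in J$, with $\eps(r)\to0$.

Let $x\in J$ and $B=B_{4r}(x)$, with $r$ small. Then $\meas(B)\asymp\meas(B\cap A)$. After one more use of Egorov's theorem, for the density of $\Phi(A)$, both are comparable with $r^n$. H\"older's inequality on $B\setminus A$ and \eqref{eq:SP} give
\[
\osc(g,B)\le C\osc(g,B\cap A)+C\eps(r)^{1-1/q}r^{1-n}|Dg|(B_{8r}(x)).
\]
The Euclidean Poincar\'e inequality gives $\osc(g,B\cap A)\le Cr^{1-n}|DG|(B_{Cr}(\Phi(x)))$. Sum over a maximal $r$-separated subset of $J$. The enlarged balls have bounded overlap both in $X$ and in $\R^n$, so
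\[
\limsup_{r\downarrow0}\frac1r\int_{\{\dist(\cdot,J)<2r\}}\osc(g,B_r(y))\di\meas(y)\le C|DG|(\Phi(J)).
\]
Let $U\supset J$ be bounded and open. By \eqref{eq:SP}, the remaining points of $U$ contribute at most $C|Dg|(\overline U\setminus J)$ to the same limit. Apply \eqref{eq:KS} and let $U$ shrink to $J$.
\end{proof}

Fix a Borel representative of $f\in\BV_\loc(X;\R^k)$. We call an $n$-chart \emph{adapted} if $f=F\circ\Phi$ a.e.\ on its domain, for some $F\in\BV_\loc(\R^n;\R^k)$. The key point in the next statement is that it concerns \emph{every} interior point of almost every geodesic.

\begin{proposition}\label{prop:rays}
For each $p\in X$ there are countably many adapted charts whose cores cover $\{\Gamma^p_t(y):0<t<1\}$ for $\meas$-a.e.\ $y$.
\end{proposition}

\begin{proof}
Fix rationals $0<a<b<c$ and an integer $\ell\ge1$, and put $I:=[a,b]$. Let $Z$ be the compact set of points $z$ with $\dist_p(z)=b$ which lie on a geodesic of length $c$ from $p$ and satisfy $\ell^{-1}r^n\le\meas(B_r(z))\le\ell r^n$ for all $r<1$. Define
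\[
\Psi:Z\times I\to X,\qquad\Psi(z,t):=\Gamma^p_{t/b}(z).
\]
Constants below may depend on these data.

\smallskip\noindent\textbf{Step 1: product charts.} We have $\dist_p(\Psi(z,t))=t$. Hence, by Corollary~\ref{cor:rays}(ii), $\Psi$ is bi-Lipschitz and $\meas(B_r(x))\asymp r^n$ for $x$ in its image and $r\le1$. On the image, then, $\meas\asymp\haus^n$. By Theorem~\ref{thm:rect} the image is countably $\haus^n$-rectifiable, with finite measure. Almost every level set of $\dist_p$ in it is countably $\haus^{n-1}$-rectifiable \cite[Section~9]{AK00a}, and each level set is bi-Lipschitz to $Z$. So $\haus^{n-1}$-almost all of $Z$ is covered by countably many compact sets $Z'$ with bi-Lipschitz embeddings $\phi:Z'\to\R^{n-1}$ \cite[Section~4]{AK00a}. For any such pair,
\begin{equation}\label{eq:product}
A:=\Psi(Z'\times I),\qquad\Phi(\Psi(z,t)):=(\phi(z),t)
\end{equation}
is an $n$-chart. Notice also that $\meas(\Psi(Z_0\times I))=0$ whenever $\haus^{n-1}(Z_0)=0$.

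\smallskip\noindent\textbf{Step 2: density along whole segments.} We claim that for every chart of the form \eqref{eq:product} and $\haus^{n-1}$-a.e.\ $z\in Z'$,
\begin{equation}\label{eq:core}
\Psi(z,t)\in A^\circ\qquad\text{for all }t\in(a,b).
\end{equation}
By Fubini's theorem, for a.e.\ $z$ the point $\phi(z)$ is a density point of $\phi(Z')$, and $\Psi(z,s)$ is an $\meas$-density point of $A$ for a.e.\ $s$. Fix such a $z$ and $t\in(a,b)$. Clearly $\Phi(A)$ has density one at $(\phi(z),t)$. Put $x=\Psi(z,t)$ and choose a density point $x_0=\Psi(z,s)$ with $s<t$.

Let $r$ be so small that $\dist_p\in I$ on $B_r(x)$, and let $y\in B_r(x)\cap X^p$. If $\Gamma^p_{s/t}(y)\in A$, then $y\in A$, by the first assertion of Corollary~\ref{cor:rays}. So $\Gamma^p_{s/t}$ maps almost all of $B_r(x)\setminus A$ outside $A$. Parts (iii) and (i) of that corollary give, for any $\eps>0$,
\[
\meas(B_r(x)\setminus A)\le\eps\,\meas(B_r(x))+C\meas(B_{Dr}(x_0)\setminus A)=\eps\,\meas(B_r(x))+o(r^n).
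\]
This proves \eqref{eq:core}.

\smallskip\noindent\textbf{Step 3: dependence of the slices on the geodesic.} Put $u_z:=f\circ\Psi(z,\cdot)$. Let $N_r(z)$ be the open $r$-neighbourhood of $\Psi(\{z\}\times I)$, and set
\[
\mathcal M(z):=\sup_{0<r<1}r^{1-n}|Df|(N_r(z)).
\]
If $N_r(z)$ meets $N_{r'}(z')$, then $\dist(z,z')\le C(r+r')$. Vitali's covering lemma therefore gives $\haus^{n-1}_\infty(\{\mathcal M>\lambda\})\le C/\lambda$, with $C$ depending also on $f$. Thus $\mathcal M$ is finite $\haus^{n-1}$-a.e.

Let $f_r(x):=f_{B_r(x)}$. By \eqref{eq:SP}, for $r<1/2$,
\begin{equation}\label{eq:tube}
\int_I\osc\big(f,B_r(\Psi(z,t))\big)\di t\le Cr^{1-n}\int_I|Df|\big(B_{2r}(\Psi(z,t))\big)\di t\le Cr\mathcal M(z).
\end{equation}
The last step holds because a given point belongs to $B_{2r}(\Psi(z,t))$ only for $t$ in an interval of length $4r$. For a.e.\ $z\in Z'$, the point $\Psi(z,t)$ is a Lebesgue point of $f$ for a.e.\ $t$. For these $z$, summing \eqref{eq:tube} over dyadic radii yields
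\[
\|u_z-f_r\circ\Psi(z,\cdot)\|_{L^1(I)}\le Cr\mathcal M(z).
\]
For two such points $z,z'$, close to each other, take $r=C\dist(z,z')$ so that $B_r(\Psi(z',t))\subset B_{2r}(\Psi(z,t))$ for all $t$. One more application of \eqref{eq:tube} gives
\begin{equation}\label{eq:slices}
\|u_z-u_{z'}\|_{L^1(I)}\le C\dist(z,z')\big(\mathcal M(z)+\mathcal M(z')\big).
\end{equation}

\smallskip\noindent\textbf{Step 4: extension.} Consider the measurable set of $z\in Z'$ with $u_z\in\BV(I;\R^k)$. Up to an $\haus^{n-1}$-null set, split it into countably many compact sets $Z''$ on which $\mathcal M$ and $\|u_z\|_{\BV}$ are bounded and \eqref{eq:slices} holds. The map $\phi(z)\mapsto u_z$ is Lipschitz from $\phi(Z'')$ to $L^1(I;\R^k)$. Whitney's partition of unity extends it to a Lipschitz map $\mathcal U:\R^{n-1}\to L^1(I;\R^k)$, whose values are convex combinations of the $u_z$. In particular they are bounded in $\BV$. Define
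\[
F(w,t):=\mathcal U(w)(t)\quad\text{for }t\in I,\qquad F(w,t):=0\quad\text{for }t\notin I.
\]
The difference quotients of $F$ in each coordinate direction are bounded in $L^1_\loc$. Hence $F\in\BV_\loc(\R^n;\R^k)$, and the chart \eqref{eq:product} built on $Z''$ is adapted.

\smallskip\noindent\textbf{Step 5: conclusion.} Collect these charts over all choices of $a,b,c,\ell$. For each choice we have discarded an $\haus^{n-1}$-null subset $Z_0$ of $Z$; we add to it the points of the sets $Z''$ at which \eqref{eq:core} fails. Almost every $y$ has the following three properties.
\begin{itemize}
\item $y\in X^p\setminus\{p\}$ and $\meas(B_r(y))\asymp r^n$ for $r\le1$, by Theorem~\ref{thm:rect}.
\item $t\mapsto f(\Gamma^p_t(y))$ belongs to $\BV_\loc(0,1)$, by Theorem~\ref{thm:ADM} and Corollary~\ref{cor:rays}(i).
\item The geodesic from $p$ to $y$ misses all the sets $Z_0$. Otherwise $\Gamma^p_t(y)$ would belong to the $\meas$-null set $\Psi(Z_0\times I)$ for some rational $t>0$.
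\end{itemize}
Given such a $y$ and $t\in(0,1)$, choose $a<t\dist_p(y)<b<c<\dist_p(y)$. By Corollary~\ref{cor:rays}(ii), the point of the geodesic at distance $b$ from $p$ belongs to $Z$ for large $\ell$. It therefore belongs to some $Z''$, and \eqref{eq:core} applies.
\end{proof}

It remains to show that geodesics see all of the total variation.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $|Df|$ is $\sigma$-finite, there is a countable family of adapted charts such that the union $\Omega$ of their cores contains the core of every adapted chart, up to a $|Df|$-null set. Property (i) holds by definition and (iii) follows from Lemma~\ref{lem:compare}. We prove (ii).

Fix $B=B_r(x)$ with $r\le1$, and $p\in B$. For $y\in B\cap X^p$ put $\gamma^y_t:=\Gamma^p_{(1+t)/2}(y)$, and consider
\[
\nu_p:=\int_B(\gamma^y)_\#|D(f\circ\gamma^y)|\di\meas(y).
\]
By Theorem~\ref{thm:ADM} and Corollary~\ref{cor:rays}(i), $\nu_p\le Cr|Df|\res B_{2r}(x)$ with $C=C(K,N)$. By Proposition~\ref{prop:rays}, $\nu_p$ is concentrated on countably many cores of adapted charts, and hence on $\Omega$. Therefore
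\[
\int_B|f(y)-f(\Gamma^p_{1/2}(y))|\di\meas(y)\le\nu_p(X)\le Cr\,|Df|(\Omega\cap B_{2r}(x)).
\]
Average over $p\in B$ and use the symmetry of the midpoint:
\[
\osc(f,B_r(x))\le Cr\,\frac{|Df|(\Omega\cap B_{2r}(x))}{\meas(B_r(x))}.
\]
By \eqref{eq:KS} and doubling, $|Df|(U)\le C|Df|(\Omega\cap\overline U)$ for every bounded open set $U$. Letting $U$ shrink to a compact subset of $X\setminus\Omega$, we obtain $|Df|(X\setminus\Omega)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:DG}]
Apply Theorem~\ref{thm:main} to $\chi_E$. By the coarea formula there is $s\in(0,1)$ such that all the sets $E_i:=\{F_i>s\}$ have locally finite perimeter. We still have $\chi_E=\chi_{E_i}\circ\Phi_i$ a.e.\ on $A_i$. Lemma~\ref{lem:compare} and De Giorgi's theorem in $\R^n$ \cite[Theorem~3.59]{AFP00} give
\[
|D\chi_E|\res A_i^\circ\asymp\haus^{n-1}\res\Sigma_i,\qquad\Sigma_i:=A_i^\circ\cap\Phi_i^{-1}(\mathcal FE_i),
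\]
where the reduced boundary $\mathcal FE_i$ is countably $(n-1)$-rectifiable. Take $\Sigma=\bigcup_i\Sigma_i$, after removing an $\haus^{n-1}$-null set.

Let $x\in\Sigma_i$. Both $A_i$ and its image have density one at the relevant point. So, along a subsequence of any sequence of scales, the rescalings of $\Phi_i$ converge to a bi-Lipschitz bijection from the tangent space onto $\R^n$. It takes $\mu$ to a measure comparable with $\Leb^n$. The rescalings of $E_i$ at $\Phi_i(x)$ converge to a half-space, and therefore those of $E$ converge to its preimage.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
Let $\mathcal N_x(\xi)$ be the density of $|D^s(\xi\cdot f)|$ with respect to $|D^sf|$, defined first for rational $\xi$ and then by continuity. For $|D^sf|$-a.e.\ $x$ it is a seminorm. Charts preserve null sets, so Theorem~\ref{thm:main}(iii) holds also for the singular parts. By Alberti's theorem \cite{A93}, the polar matrix of $D^sF_i$ has rank one $|D^sF_i|$-a.e. Hence, for $|D^sf|$-a.e.\ $x\in A_i^\circ$, the kernel of $\mathcal N_x$ contains a hyperplane. Such a seminorm has the form $|\xi\cdot v(x)|$.
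\end{proof}

\appendix
\section{Appendix}\label{sec:app}

We prove here the two lemmas postponed from Section~\ref{sec:short}. The arguments are those of the classical theory of the obstacle problem; compare \cite[Chapters~7--8]{BB11}.

\begin{proof}[Proof of Lemma~\ref{lem:dip}]
Let $g:=\psi-Mr^2\omega$, where $\omega:X\to[0,1]$ is Lipschitz, equals $1$ on $B_{r/2}(x)$ and vanishes outside $B_r(x)$. Let $f$ minimize
\[
\int_{B_{2r}(x)}\big(H(\di f)+2Mf\big)\di\meas\qquad\text{among $f\ge g$ with $f-\psi\in W_0^{1,2}(B_{2r}(x))$.}
\]
By convexity of $H$ and $\Delta\psi\le M$, replacing $f$ with $\min\{f,\psi\}$ does not increase the energy. So we may assume $g\le f\le\psi$, and then $f=\psi$ outside $B_r(x)$. Upward variations give $\Delta f\le2M$ in $B_{2r}(x)$, and thus in $U$. Downward variations give equality for test functions bounded by a multiple of $f-g$.

\smallskip\noindent\emph{Continuity.} Fix $z\in B_{2r}(x)$. Let $k_\varrho$ and $S_\varrho$ be the essential infimum and supremum of $f$ on $B_\varrho(z)$, and let $k\le S$ be their limits as $\varrho\downarrow0$. Then $k\ge g(z)$. Lemma~\ref{lem:harnack}, applied to $f-k_{L\varrho}$, shows that $f$ has approximate limit $k$ at $z$. Suppose that $k<k'<S$. Near $z$ we have $g\le k'$, so $S_{L\varrho}-\max\{f,k'\}$ is a nonnegative $0$-supersolution in $B_{L\varrho}(z)$ for small $\varrho$. The same lemma shows that $\max\{f,k'\}$ has approximate limit $S$, a contradiction. Hence $k=S$ at every $z$, and $f$ has a continuous representative.

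\smallskip\noindent\emph{Depth.} Let $v:=\psi-f$ and $b:=\nabla\psi-\nabla f$. In the open set $B_{r/2}(x)\cap\{v<Mr^2\}$ we have $f>g$, so $\dive b\le-M$ there. Put $\varrho:=r/(2L)$ and let $\eta$ be a $C/r$-Lipschitz cut-off supported in $B_{r/2}(x)$, equal to $1$ on $B_\varrho(x)$. For $0<\lambda\le Mr^2/2$, testing with $\eta^2(\lambda-v)_+$ and using Young's inequality gives
\[
M\int\eta^2(\lambda-v)_+\di\meas\le C\lambda^2r^{-2}\meas(B_\varrho(x)).
\]
Take $\lambda=cMr^2$ with $c$ small. Then $v\ge\lambda/2$ on at least half of $B_\varrho(x)$. Since $\min\{v,\lambda\}$ is a nonnegative $0$-supersolution in $B_{L\varrho}(x)$, Lemma~\ref{lem:harnack} gives $v(x)\ge\lambda/C$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
Multiplying the functions by a constant, assume $Mr^2=1$. Fix a small $\eps$ and a large integer $J$. For $0\le j\le J$ put
\[
B^j:=B_{\eps L^{-j}r}(y),\qquad S_i^j:=\sup_{B^j}w_i.
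\]
If $\theta\le\eps L^{-J}$, then $c\le S_i^j\le1$. Suppose the conclusion fails. For $\theta$ small enough in terms of $c,\eps,J$, doubling implies that $\min\{w_1,w_2\}\le c/2$ on at least two thirds of each $B^j$. So for each $j\ge1$ there is $i$ such that $S_i^{j-1}-w_i\ge c/2$ on a third of $B^j$. This function is a nonnegative $M$-supersolution in $B^{j-1}$, and Lemma~\ref{lem:harnack} yields
\[
S_i^{j-1}-S_i^j\ge c'-\eps^2,
\]
with $c'=c'(c,K,N,\Lambda)>0$. Choose $\eps^2\le c'/2$. Then $S_1^j+S_2^j$ drops by at least $c'/2$ at every step, which is impossible when $J>4/c'$.
\end{proof}

\end{document}
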